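# Learning Poisson Multinomial Distributions in Subexponential Time

Claude

*Autonomous unpublished manuscript*

## Abstract

An $(n,k)$-Poisson Multinomial Distribution (PMD) is the law of the histogram of $n$ independent draws from $k$ categories, each draw having its own distribution. The known algorithms for learning PMDs in total variation distance take time exponential in $k$, and Diakonikolas, Kane and Stewart left the high-dimensional case open. We show that the exponential dependence can be avoided. For an absolute constant $c>0$, every $(n,k)$-PMD can be learned to error $\epsilon$ in time
$$\exp\big((k^{1-c}+\log(1/\epsilon))\cdot\mathrm{polylog}(nk)\big).$$
No separation, genericity or variance assumption is needed.

The algorithm rests on a new structure theorem. From low-degree moments we compute a reference PMD, and we prove that the target is close to a linear combination of subexponentially many explicit modifications of it. Moments alone cannot suffice: we exhibit two PMDs at distance at least $1/2$ that share all moments of degree up to $k/10$.

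## 1 Introduction

### 1.1 Background and Motivation

A $k$-categorical random variable (CRV) takes values among the $k$ standard basis vectors, and an $(n,k)$-PMD is a sum of $n$ independent CRVs. PMDs describe aggregated data, such as vote totals or the strategy counts in an anonymous game. The learner sees independent copies of the sum and never sees the summands.

For fixed $k$, Diakonikolas, Kane and Stewart [DKS16] gave a nearly optimal learning algorithm, with running time $O(k^{6k}\log^{3k}(k/\epsilon)/\epsilon^2)\cdot\log n$. Their first open problem asks for the complexity of learning when the dimension is large. The difficulty is computational, since $\mathrm{poly}(k/\epsilon)$ samples suffice given time $2^{\mathrm{poly}(k/\epsilon)}$ [DKT15]. To our knowledge, no algorithm with running time $2^{o(k)}$ was known, even for $n=k$ and constant $\epsilon$. This raises the following question:

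> Does learning a PMD require time exponential in the dimension?

### 1.2 Our Results

**Distribution Learning.** Our main theorem gives a negative answer.

**Theorem 1.1 (Subexponential Learning).** *There are absolute constants $c,C>0$ and an algorithm with the following guarantee. Given $\epsilon\in(0,1/2)$ and samples from an arbitrary $(n,k)$-PMD $P$, it runs in time*
$$\exp\Big(O\big((k^{1-c}+\log(1/\epsilon))\log^C(nk)\big)\Big).$$
*With probability at least $9/10$, it outputs a sampler for a distribution within total variation distance $\epsilon$ of $P$. The sampler obeys the same time bound.*

In particular, for some $c'>0$, the time is $2^{O(k^{1-c'})}$ whenever $n\le 2^{k^{c'}}$ and $\epsilon\ge2^{-\sqrt k}$. The theorem falls short of polynomial time. The constant $c$ is small and we have not optimized it, and the number of samples is bounded only by the running time.

**Structure of PMDs.** The algorithm is based on the following statement, made precise in Theorem 5.1.

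**Informal Theorem.** *From the moments of $P$ of degree $\tilde O(k^{2/5})$, one can compute a PMD $Q$ and a Poisson noise distribution $N$ with the following property. $P$ is close to a linear combination of distributions obtained from $Q*N$ by deleting $\tilde O(k^{1-c})$ summands and translating by $\tilde O(k^{1-c})$ steps.*

**Limits of Moment Matching.** The coefficients of this combination must be learned from samples, because low-degree moments do not determine them.

**Theorem 1.2.** *For every $k\ge5$, there are two $(\lfloor k^2/10\rfloor,k)$-PMDs at total variation distance at least $1/2$ whose moments of degree at most $k/10$ coincide.*

There are $2^{\Omega(k)}$ moments of that degree, so the direct method of moments is exponential.

### 1.3 Our Approach and Techniques

**A reference PMD.** The moments of $P$ tell us what it would look like to draw many times from one random summand. The posterior mean of that summand is usually close to the summand itself. Rounding the posterior means gives a PMD $Q$ whose summands are local averages of those of $P$. The two PMDs may still be at distance nearly $1$.

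**Two couplings.** We connect $P$ to $Q$ through an intermediate distribution, in which the rare outcomes of each summand are detached and pooled into a Poisson flow. Each of the two steps is a coupling of independent summands. The variance of the discrepancy is a small fraction of the variance of $Q$.

**From couplings to low-degree expansions.** We add noise along a spectral sparsifier of the covariance graph of $Q$. We then show that the noisy target depends on the discrepancies of the coupling essentially through a polynomial of degree $\tilde O(k^{1-c})$.

Fourier estimates alone lose a factor $(nk)^{O(k)}$ in this step. We embed the quantity of interest in an analytic family. Positivity controls the family on a long real segment, and the Fourier estimate controls it on a large disk. The two-constants theorem then reduces the loss to $(nk)^{O(k^{1-c})}$. The same device removes the noise at the end.

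**Learning the coefficients.** We fit the combination by convex optimization, evaluating the basis distributions as permanents.

### 1.4 Related and Prior Work

The closest works are [DKS16], [DKT15] and [DDKT16]. The last learns PMDs in time $\mathrm{poly}(k/\epsilon)^{k^2}$. De, Long and Servedio [DLS18] learn one-dimensional projections of PMDs with a constant number of categories.

We use the Gaussian-type decay of the Fourier transform from [DKS16], and the idea of sparsifying the covariance Laplacian from [DDKT16]. Complex analysis has been used to invert noise in population recovery [MS13, PSW17]. Our bound on Efron–Stein tails is modeled on the maximal correlation inequality of [DKaS01].

Three further ingredients are adaptations of standard ones: the Gaussian shift in Lemma 4.3 comes from the proof of the dual Sudakov inequality, the tree rounding in Section 3 from capacitated clustering, and the loss in Section 6 is the matching loss of [AHW95]. The example in Section 7 was suggested by broken translation symmetry in one-dimensional particle systems [AGL01].

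### 1.5 Organization

Section 3 constructs the reference PMD. Section 4 studies small perturbations under Poisson noise, and Section 5 proves the structure theorem. Sections 6 and 7 prove Theorems 1.1 and 1.2.

## 2 Preliminaries

**Notation.** We drop the last coordinate by setting $e_k=0$ and $z_k=1$. A signed measure $G$ on $\mathbb Z^{k-1}$, with mass $G[x]$ at $x$, is identified with the series $G(z)=\sum_xG[x]z^x$. Products are therefore convolutions. We write $G^*$ for the reflection of $G$. The *torus* is the set where all $|z_a|=1$, and a *jump* is a vector $e_b-e_a$.

A CRV $p$ is the polynomial $\sum_ap_az_a$, and the target is $P=\prod_{i=1}^np_i$. For any such product we write $P_S=\prod_{i\notin S}p_i$.

For $h\in\mathbb C^k$, let $V_p(h)=\mathrm{Var}_{a\sim p}(h_a)$ and $V_P=\sum_iV_{p_i}$. The form $V_P$ is the Laplacian form of a graph on $[k]$. On the torus $|p(z)|^2=1-V_p(z)$, so
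$$|P(z)|\le e^{-V_P(z)/2}.\tag{1}$$

**Parameters.** Let $A$ be a sufficiently large absolute constant, and put
$$\delta=k^{-1/5},\qquad \kappa=\delta^{1/5},\qquad \gamma=\kappa^{1/A},\qquad L=\log(nk),\qquad W=(nk)^3.$$
The notation $\tilde O$ hides powers of $L$. A quantity is *negligible* if the constants can be chosen to make it smaller than any prescribed fixed power of $1/(nk)$.

If $k$ is bounded or $\log(1/\epsilon)>k$, the algorithm of [DKS16] already proves Theorem 1.1. We therefore assume that $k$ is large and $\log(1/\epsilon)\le k$.

**Norms.** For a distribution $H$ and $r\ge1$, let
$$\|G\|_{r,H}=\Big(\sum_x|G[x]|^rH[x]^{1-r}\Big)^{1/r}.$$
This is nondecreasing in $r$ and equals $\|G\|_1$ at $r=1$. By joint convexity, any random pair $(G,H)$ satisfies
$$\|\mathbb EG\|^r_{r,\mathbb EH}\le\mathbb E\|G\|_{r,H}^r.\tag{2}$$
Likewise, the norm does not increase if $G$ and $H$ are pushed forward by the same map, or convolved with the same distribution. We also use the submultiplicative norm
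$$\mathrm{size}(G)=\sum_x|G[x]|\,\gamma^{-3\|x\|_1}.$$

**Tools.** We rely on three known facts.

**Fact 2.1** ([BSS12]). *Given a weighted graph on $k$ vertices, one can compute in polynomial time a weighted graph with $O(k)$ edges whose Laplacian form is between $1$ and $2$ times that of the input.*

**Fact 2.2** ([JSV04]). *The permanent of a nonnegative matrix can be approximated to relative error $\eta$, with failure probability $\beta$, in time polynomial in the input length, $1/\eta$ and $\log(1/\beta)$.*

**Fact 2.3** (Two constants). *Let $\Phi$ be an entire function with values in a Banach space, and let $R\ge100$ and $\Delta\ge0$. Suppose that $\|\Phi(s)\|\le Z$ for real $s\in[8,R]$, and that $\|\Phi(s)\|\le Ze^{\Delta}$ for $|s|\le R$. Then $\|\Phi(s)\|\le Ze^{O(\Delta/\sqrt R)}$ for $|s|\le3$.*

Indeed, $\log\|\Phi\|$ is subharmonic. In the disk $|s|<R$ slit along $[8,R]$, the outer circle has harmonic measure $O(R^{-1/2})$ from any point with $|s|\le 3$, by Beurling's estimate.

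## 3 A Reference PMD from Low-Degree Moments

The following proposition provides CRVs that are local, doubly stochastic averages of the unknown ones.

**Proposition 3.1.** *In time $\exp(\tilde O(k^{2/5}))$ one can compute CRVs $q_1,\dots,q_n$ such that the following holds with probability at least $19/20$. For some ordering of the $p_i$ and some doubly stochastic matrix $K$:*

1. *All $K_{ii}$ are positive, and $d_{TV}(p_i,q_j)\le\delta/4$ whenever $K_{ji}>0$.*
2. *With $\bar q_j=\sum_iK_{ji}p_i$, the sum $\sum_j\|q_j-\bar q_j\|_1$ is negligible.*

*Proof.* Distances in this proof are total variation distances. Put $\varrho=\delta/200$, and let $s$ be a large constant multiple of $L/\varrho^2$.

*Moments.* For the histogram $X\in\mathbb Z^k$, we have the formal identity
$$\log\mathbb E\prod_a(1+w_a)^{X_a}=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\sum_i(p_i\cdot w)^j.\tag{3}$$
So the entries of $\sum_ip_i^{\otimes j}$ are polynomials in the moments of $X$ of degree at most $j$. These polynomials are $(nk)^{O(j)}$-Lipschitz on the relevant range. From $(nk)^{O(s)}$ samples we therefore obtain a nonnegative estimate of $\sum_ip_i^{\otimes(s+1)}$ with negligible $\ell_1$ error.

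*Labels.* Call $\alpha\in[k]^s$ a *label*, and let $v(\alpha)=\sum_ip_i^{\otimes s}(\alpha)\,p_i$. We have an estimate $\tilde v(\alpha)$ of this vector. Give $\alpha$ the *weight* $\|\tilde v(\alpha)\|_1$ and the *position* $\tilde v(\alpha)/\|\tilde v(\alpha)\|_1$.

Draw $\alpha\sim p_i^{\otimes s}$. If $p_j$ is at distance at least $\varrho/4$ from $p_i$, then
$$\mathbb E\sqrt{p_j^{\otimes s}(\alpha)/p_i^{\otimes s}(\alpha)}\le(1-\varrho^2/32)^s,$$
which is negligible. By Markov's inequality, $v(\alpha)/\|v(\alpha)\|_1$ is within $\varrho/2$ of $p_i$ except with negligible probability. Hence the position of $\alpha$ is within $\varrho$ of $p_i$ except with negligible probability. In particular, the labels within $\varrho$ of $p_i$ have total weight at least $1-\eta$, for a known negligible $\eta$.

*Rounding.* Call a position *heavy* if the labels within $2\varrho$ of it weigh at least $1-\eta$. Every position within $\varrho$ of some $p_i$ is heavy. Choose a maximal set of heavy positions at pairwise distances greater than $4\varrho$, and call them *centers*. Assign each label to its nearest center, so that every center receives weight at least $1-\eta$.

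Join two centers if they are within $10\varrho$ of each other. The labels within $\varrho$ of $p_i$ go to centers within $5\varrho$ of $p_i$, and these lie in one connected component. So the weight of each component is negligibly close to an integer.

Process a spanning tree of each component from the leaves up. Each non-root center passes the fractional part of its current weight to its parent, splitting labels if necessary and using its original labels first. At most $\eta$ of what it passes is weight it received. At the end, each center $u$ holds weight negligibly close to an integer $n_u$, and $\sum_un_u=n$. All but negligible weight is held within $14\varrho$ of its position. Output $n_u$ copies of the weighted mean of the positions held by $u$.

*The matrix.* For a copy $j$ of $u$, let $\tilde K_{ji}$ be the $p_i^{\otimes s}$-mass of the labels held by $u$, divided by $n_u$. Up to negligible errors, $\tilde K$ is doubly stochastic, is supported on pairs with $d_{TV}(p_i,q_j)\le30\varrho$, and satisfies $q_j=\sum_i\tilde K_{ji}p_i$.

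Zero out the entries outside that support. The row and column sums are then $1\pm\eta'$, with $\eta'$ negligible. Now subtract multiples of permutation matrices, as in the proof of Birkhoff's theorem. Hall's condition holds as long as the remaining sums are $\sigma\pm\eta'$ with $\sigma>2n\eta'$. Normalizing the subtracted part gives $K$. Finally, order the $p_i$ so that the identity is one of the permutations used. ∎

From now on we fix $Q=\prod_jq_j$ and assume the conclusions of Proposition 3.1.

## 4 Small Perturbations under Poisson Noise

In this section we show that two sums whose summands can be closely coupled are related by a low-degree expansion, once noise is added.

### 4.1 The Noise

Apply Fact 2.1 to $V_Q(h)+\sum_a|h_a-h_k|^2$, and raise every edge weight below $1$ to $1$. This gives a graph with $O(k)$ edges and weights $\Gamma_e\ge1$, of total weight $O(n+k)$. Its Laplacian form satisfies
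$$\Gamma(h)\ge V_Q(h)+\sum_a|h_a-h_k|^2,\qquad \Gamma(z)\le2V_Q(z)+O(k)\ \text{ on the torus}.\tag{4}$$
Setting $h_k=0$, we also regard $\Gamma$ as a positive definite matrix. Identify each edge $e$ with a jump, put $\lambda_e=\gamma\Gamma_e$, and define
$$N=\exp\Big(\sum_e\lambda_e(z^e+z^{-e}-2)\Big).$$
Thus $N$ makes a Poisson number of jumps in each direction along each edge. On the torus, $N(z)=e^{-\gamma\Gamma(z)}$.

We also need a version with heavier tails. Let $\xi$ be the distribution on $\mathbb Z$ with $\xi[0]=1-\gamma$ and $\xi[j]\propto j^{-2}e^{-|j|/W}$ for $j\ne0$. Put $U=N\cdot\xi^{\otimes(k-1)}$. Then, pointwise,
$$N\le e^{2\gamma k}U,\qquad z^wU\le\gamma^{-2\|w\|_1}U,\qquad U[x]\ge e^{-O(kL)-2\|x\|_1/W}.\tag{5}$$
The last bound uses that $N$ has mass at least $1/2$ on $\{\|x\|_1\le W\}$.

We record two consequences. First, let $B$ be any distribution. In the norm $\|\cdot\|_{r,BU}$, multiplication by $G$ has operator norm at most $\mathrm{size}(G)$. Discarding the terms of $G$ with $\|x\|_1>D$ changes this operator by at most $\gamma^D\mathrm{size}(G)$.

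Second, Parseval's identity gives
$$\|G\|_{2,U}^2\le e^{O(kL)}\sum_{\zeta\in\{e^{\pm1/W}\}^{k-1}}\int_{\text{torus}}|G(\zeta z)|^2\,dz,\tag{6}$$
where $dz$ is the uniform probability measure.

### 4.2 The Cost of a Translation

The following quantity measures how hard it is to hide a translation in the noise. Define
$$\chi(y)=\min_{u\in\mathbb R^{k-1}}\Big(\|u\|_1+\gamma^{-3}(y-u)^T\Gamma^{-1}(y-u)\Big)=\max_{\|h\|_\infty\le1}\Big(h\cdot y-\tfrac14\gamma^3\Gamma(h)\Big).$$
The two expressions agree by convex duality. Note that $\chi(y+y')\le2\chi(y)+2\chi(y')$.

**Lemma 4.1.** *Let $y\in\mathbb Z^{k-1}$.*

*(a) We have $\|z^yU\|_{4,U}^4\le\gamma^{-C_1(\chi(y)+\gamma k)}$, where the constant $C_1\ge1$ does not depend on $A$.*

*(b) If $t\ge\max(\chi(y),\gamma k)$, there is $G$ with $\mathrm{size}(G)\le e^{\tilde O(t)}$ and $\|z^yN-GN\|_{2,U}\le e^{-t}$.*

*Proof.* We first express $y$ as a cheap integer flow. Write $\chi=\chi(y)$ and let $u$ be the minimizer. Route $y-u$ as the electrical flow $I$ in $\Gamma$, so that $\sum_eI_e^2/\Gamma_e\le\gamma^3\chi$. Route $u$ on separate edges joining each vertex to $k$.

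Flow polytopes with integer data are integral. Hence $(u,I)$ is the mean of a random integer flow $(w,J)$ for $y$, in which each coordinate is rounded up or down. We have $\mathbb E\|w\|_1=\|u\|_1$ and $\mathbb EJ_e^2\le I_e^2+|I_e|$. Since $\sum_e1/\Gamma_e=O(k)$, the Cauchy–Schwarz inequality gives
$$\mathbb E\sum_eJ_e^2/\lambda_e\le\gamma^2\chi+O\big(\sqrt{\gamma\chi k}\big)=O(\chi+\gamma k).$$
Fix an outcome for which $\|w\|_1+\sum_eJ_e^2/\lambda_e=O(\chi+\gamma k)$. Move the flow on each edge with $|J_e|>\lambda_e$ into $w$, which increases $\|w\|_1$ by at most $2\sum_eJ_e^2/\lambda_e$. After orienting the edges, we have
$$y=w+\sum_eJ_e\,e,\qquad0\le J_e\le\lambda_e,\qquad\|w\|_1+\beta=O(\chi+\gamma k),$$
where $\beta=\sum_eJ_e^2/\lambda_e$.

(a) Translating a Poisson($\lambda$) count $v$ by $J\le\lambda$ has likelihood ratio at most $(v/\lambda)^J\le e^{J(v-\lambda)/\lambda}$. The fourth moment of this ratio is $e^{O(J^2/\lambda)}$. Multiply over the edges and push forward to get $\|z^{y-w}U\|_{4,U}^4\le e^{O(\beta)}$. Now apply (5) to $z^w$.

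(b) Put $x_e=z^e-1$, so that $z^{y-w}=\sum_\alpha\prod_e\binom{J_e}{\alpha_e}x_e^{\alpha_e}$. At the level of the Poisson counts, the density of $x^\alpha N$ relative to $N$ is a product of Charlier polynomials. These products are orthogonal, with squared norms $\prod_e\alpha_e!/\lambda_e^{\alpha_e}$.

So the terms with $|\alpha|>D$ contribute at most $\sum_{j>D}\beta^j/j!\le2^{-D}e^{2\beta}$ to the squared $\|\cdot\|_{2,N}$ norm. Let $G$ be $z^w$ times the remaining terms, with $D=\tilde O(t)$, and use (5). The size bound follows from $\sum_eJ_e=O(n+k)$. ∎

### 4.3 Small Families

**Definition 4.2.** Let $y_1,\dots,y_n$ be independent random vectors, where $y_i$ is presented as a sum of a random number $\nu_i$ of jumps. The family is *small* if:

1. $\|\sum_i\mathbb Ey_i\|_1\le1$.
2. $\mathbb E[\kappa^{-\nu_i}\mathbf 1_{\nu_i>0}]\le1$ for every $i$.
3. For all $h$, we have $\sum_i\mathbb E\big[\kappa^{-\nu_i}\sum|h_a-h_b|^2\big]\le\kappa\,\Gamma(h)$, where the inner sum is over the jumps $e_b-e_a$ of $y_i$.

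We write $\mu_i$ for the law of $y_i$, and $\Lambda=\sum_i(\mu_i+\mu_i^*-2)$. Condition 2 gives $\Pr[y_i\ne0]\le\kappa$ and $\mathrm{size}(\mu_i-1)\le1/2$, and hence $\mathrm{size}(\mu_i^{-1})\le2$. For $s\ge0$, the measure $e^{s\Lambda}$ is a symmetric compound Poisson distribution.

The next lemma says that the sum of a small family is cheap, with very high probability.

**Lemma 4.3.** *Let $y=\sum_iy_i+\Pi$, where $(y_i)$ is small and $\Pi\sim e^{s\Lambda}$ is independent of it, with $0\le s\le\kappa^{-1/2}$. For $\theta=4C_1\log(1/\gamma)$, we have $\mathbb Ee^{\theta\chi(y)}\le e^{\gamma k}$.*

*Proof.* The summands of $y$ are lists of jumps. Let $\omega$ be their intensity measure, and let $\nu$ denote the length of a list. For any function $\varphi$ vanishing on the empty list,
$$\log\mathbb E\exp\Big(\sum\varphi\Big)\le\int(e^\varphi-1)\,d\omega.$$
By Condition 3,
$$\mathcal L(h):=\int\kappa^{-\nu}\sum|h_a-h_b|^2\,d\omega\le3\sqrt\kappa\,\Gamma(h).$$

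Call a jump $v$ *long* if $v^T\Gamma^{-1}v>\gamma^4$, and *short* otherwise. Taking the trace against $\Gamma^{-1}$ gives
$$\int\kappa^{-\nu}\,\#\{\text{long jumps}\}\,d\omega\le3\sqrt\kappa\,\gamma^{-4}k\le\gamma^2k.\tag{7}$$
Write $y=y'+y''$ for the long and short parts, so that $\chi(y)\le\|y'\|_1+\chi(y'')$. Since $e^{4\theta}\le1/\kappa$ for large $A$, inequality (7) gives $\mathbb Ee^{2\theta\|y'\|_1}\le e^{\gamma^2k}$.

For $y''$, we replace the maximum defining $\chi$ by a Gaussian average. Let $\sigma=4\theta/\gamma^3$ and $g\sim\mathcal N(0,\sigma\Gamma^{-1})$. Let $\mathcal K_b$ be the set of vectors $g$ with $|g\cdot v|\le b$ for all short jumps $v$. Each such $g\cdot v$ has variance at most $4\theta\gamma$, so $\Pr[\mathcal K_1]\ge1/2$.

If $\|h\|_\infty\le2\theta$, then $h+\mathcal K_1\subseteq\mathcal K_{5\theta}$. Translating the Gaussian by $h$ and using the symmetry of $\mathcal K_1$, we obtain
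$$\mathbb E_g\big[\mathbf 1_{\mathcal K_{5\theta}}e^{g\cdot y''}\big]\ge\tfrac12\exp\big(h\cdot y''-\Gamma(h)/2\sigma\big).$$
The maximum of the right side over such $h$ is $\frac12e^{2\theta\chi(y'')}$.

Now fix $g\in\mathcal K_{5\theta}$. The inequalities $e^u-1\le u+u^2e^{|u|}$ and $\nu e^{5\theta\nu}\le\kappa^{-\nu}$ give
$$\log\mathbb Ee^{g\cdot y''}\le g\cdot\mathbb Ey-g\cdot\mathbb Ey'+\mathcal L(g).$$
By Condition 1 and (4), we have $|g\cdot\mathbb Ey|\le\sqrt{\Gamma(g)}\le\sqrt\kappa\,\Gamma(g)+\kappa^{-1/2}$. By (7), we have $|g\cdot\mathbb Ey'|\le(\gamma^2k+\mathcal L(g))/2$. The right side is therefore at most $6\sqrt\kappa\,\Gamma(g)+2\gamma^2k$.

Finally, $\Gamma(g)/\sigma$ is chi-squared with $k-1$ degrees of freedom, and $12\sqrt\kappa\,\sigma\le\gamma^2$. Averaging over $g$ gives $\mathbb Ee^{2\theta\chi(y'')}\le2e^{3\gamma^2k}$. The Cauchy–Schwarz inequality completes the proof. ∎

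### 4.4 From a Coupling to an Expansion

We now prove the main lemma of this section.

**Lemma 4.4.** *Let $(X_i,Y_i)$, $i\in[n]$, be independent pairs with marginal laws $a_i$ and $b_i$, such that $y_i=X_i-Y_i$ is a small family. Assume that $a_i$ and $b_i$ have size $\gamma^{-O(1)}$, and that $\Pr[\|Y_i\|_1\le1]\ge1/2$. Put $B=\prod_ib_i$.*

*For every $t\ge\gamma k$ there are series $G_S$, indexed by sets with $|S|\le\tilde O(t)$, such that $\sum_S\mathrm{size}(G_S)\le e^{\tilde O(t)}$ and*
$$\Big\|N\prod_ia_i-\sum_SG_SB_SN\Big\|_{2,BU}\le e^{-t}.$$

*Proof.* Consider the random measure $f=Nz^{\sum_iy_i}$ and its Efron–Stein decomposition
$$f=\sum_Sf_S,\qquad f_S=N\prod_{i\in S}(z^{y_i}-\mu_i)\prod_{i\notin S}\mu_i.$$
The $f_S$ are orthogonal for the norm $\|\cdot\|_*^2=\mathbb E\|\cdot\|_{2,U}^2$. To bound the high-degree part, we amplify it. Let
$$f^\sharp=\sum_S2^{|S|}f_S=N\prod_i\big(\mu_i+2(z^{y_i}-\mu_i)\big).$$

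**Claim 4.5.** $\|f^\sharp\|_*\le e^{\tilde O(\gamma k)}$.

*Proof.* We apply Fact 2.3 to $\Phi(s)=e^{s\Lambda}f^\sharp$, with $R=\kappa^{-1/2}$.

First let $s\in[8,R]$ be real. Write $\Pi=\sum_i\Pi_i$, with independent $\Pi_i\sim e^{s(\mu_i+\mu_i^*-2)}$. For each $v\ne0$, the part of $\Pi_i$ coming from $\mu_i$ contains a Poisson number $n_v$ of copies of $v$, with mean $s\mu_i[v]$. For a function $\varphi$, put $\bar\varphi(v)=\mathbb E\varphi(v+\Pi_i)$. Then
$$\bar\varphi(v)-\bar\varphi(0)=\mathbb E\Big[\varphi(\Pi_i)\Big(\frac{n_v}{s\mu_i[v]}-1\Big)\Big].$$
Bessel's inequality and $\Pr[y_i=0]\ge1/2$ give
$$\mathrm{Var}\,\bar\varphi(y_i)\le\sum_v\mu_i[v]\,|\bar\varphi(v)-\bar\varphi(0)|^2\le\frac{\mathrm{Var}\,\varphi(\Pi_i)}s\le\frac{\mathrm{Var}\,\varphi(y_i+\Pi_i)}4.$$
So conditioning on $y_i$ and then doubling the mean-zero part is an $L^2$ contraction. The tensor product of these contractions maps $Nz^{\sum_i(y_i+\Pi_i)}$ to $\Phi(s)$. By (5) and Lemmas 4.1(a) and 4.3, it follows that $\|\Phi(s)\|_*\le e^{\tilde O(\gamma k)}$.

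Next let $s$ be complex, with $|s|\le R$. On the torus,
$$|\Lambda(z)|=\sum_i\mathbb E|z^{y_i}-1|^2\le\kappa\Gamma(z),\qquad\mathbb E|\mu_i+2(z^{y_i}-\mu_i)|^2\le1+3\,\mathbb E|z^{y_i}-1|^2.$$
Replacing $z$ by a point $\zeta z$ as in (6) changes each summand of $\Lambda$, and each of these expectations, by $O(1/W)$. It changes $\log N$ by $O((n+k)/W)$. Hence
$$\mathbb E|\Phi(s)(\zeta z)|^2\le\exp\big((-2\gamma+3\kappa+2R\kappa)\Gamma(z)+O(1)\big)=O(1),$$
and (6) gives $\|\Phi(s)\|_*\le e^{O(kL)}$. Since $R^{-1/2}\le\gamma$, Fact 2.3 at $s=0$ proves the claim. ∎

We have $N\prod_ia_i=\mathbb E[z^{\sum_iY_i}f]$. By (2) and Claim 4.5, the terms $f_S$ with $|S|>D$ contribute at most $2^{-D}e^{\tilde O(\gamma k)}$ in the norm $\|\cdot\|_{2,BU}$. Choose $D=\tilde O(t)$ so that this is at most $e^{-t}/2$. With $\mu=\prod_i\mu_i$, each remaining term is
$$\mathbb E[z^{\sum_iY_i}f_S]=\Big(\prod_{i\in S}(a_i\mu_i^{-1}-b_i)\Big)B_S\,\mu N.\tag{8}$$
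The prefactors in (8) have total size $e^{\tilde O(t)}$.

It remains to eliminate the unknown factor $\mu$. Let $t'\ge\gamma k$, and average Lemma 4.1(b) over the outcomes $y\sim\mu$ with $\chi(y)\le t'$. By Lemma 4.3, the other outcomes have probability at most $e^{\gamma k-t'}$. By the Cauchy–Schwarz inequality and Lemmas 4.1(a) and 4.3, they contribute at most $e^{\tilde O(\gamma k)-t'/2}$. We obtain $G$ of size $e^{\tilde O(t')}$ with
$$\|\mu N-GN\|_{2,U}\le e^{\tilde O(\gamma k)-t'/2}.$$
By (5) and the assumption on $Y_i$,
$$BU\ge(\gamma^2/2)^{|S|}B_SU.\tag{9}$$
So replacing $\mu$ by $G$ in all the terms (8) costs at most $e^{\tilde O(t)}\|\mu N-GN\|_{2,U}$. Taking $t'=\tilde O(t)$ large enough completes the proof. ∎

## 5 The Structure Theorem

Put $H=QU$. The following theorem says that $H$ nearly dominates the noisy target, that the noisy target lies close to a known space of subexponential dimension, and that the noise can be removed.

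**Theorem 5.1.** *Let $t\ge\sqrt\gamma\,k$.*

*(a) $\|NP\|_{4,H}\le e^{\tilde O(\gamma k)}$.*

*(b) Some linear combination of the measures $z^wQ_SN$, with $\|w\|_1,|S|\le\tilde O(t)$, is within $e^{-t}$ of $NP$ in the norm $\|\cdot\|_{3/2,H}$. Its coefficients have total absolute value $e^{\tilde O(t)}$.*

*(c) There is a Laurent polynomial $G$ of degree $\tilde O(t)$ and size $e^{\tilde O(t)}$, computable from $N$, such that $\|P-GNP\|_1\le e^{-t}$.*

### 5.1 Coupling the Target to the Reference

Coupling $p_i$ directly to $q_i$ does not give a small family. The rare outcomes of $p_i$ and $q_i$ may be entirely different, and may account for all the variance in some direction. We therefore pool the rare outcomes first.

For CRVs $u,v$, put $\langle u,v\rangle=\sum_{a,b}u_av_b|h_a-h_b|^2$, suppressing $h$. If $d_{TV}(u,v)\le1/2$, then
$$\langle u,v\rangle\le5(V_u+V_v).\tag{10}$$
To see this, note that $\langle u,v\rangle-V_u-V_v$ is the squared difference of the means of $h$. Those means lie within $\sqrt{2V_u}$ and $\sqrt{2V_v}$, respectively, of the mean under the common part of $u$ and $v$.

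Let $\bar Q=\prod_j\bar q_j$. Concavity of the variance gives $V_P\le V_{\bar Q}$. Expanding $V_{\bar q_j}=\frac12\langle\bar q_j,\bar q_j\rangle$ and applying (10) gives $V_{\bar Q}\le5V_P$. With (4) and Proposition 3.1, we conclude that
$$V_P\le V_{\bar Q}\le2\Gamma,\qquad\Gamma(z)\le10V_P(z)+O(k)\ \text{ on the torus}.\tag{11}$$

**Lemma 5.2.** *There is a distribution $M$ with two factorizations*
$$M=\prod_im_ie^{\Lambda_i}=\prod_im_ie^{\Lambda_i'}.$$
*Here the $m_i$ are CRVs, and $e^{\Lambda_i}$ and $e^{\Lambda_i'}$ are Poisson sums of jumps of total rate $O(\delta)$. Moreover, the $p_i$ can be coupled to the $m_ie^{\Lambda_i}$, and the $m_ie^{\Lambda_i'}$ can be coupled to the $q_i$, so that in both cases the differences form a small family.*

*Proof.* Since $d_{TV}(p_i,\bar q_i)\le\delta$, there are CRVs $m_i,\ell_i,\ell_i'$ with
$$p_i=(1-\delta)m_i+\delta\ell_i,\qquad\bar q_i=(1-\delta)m_i+\delta\ell_i'.$$
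Let $T=\lfloor1/4\delta\rfloor$, and define
$$m_i^{(s)}=\sum_j(K^s)_{ji}\,m_j,\qquad g_i=\frac1T\sum_{s=0}^{T-1}m_i^{(s)}.$$

For $s\le T$, every $m_j$ occurring in $m_i^{(s)}$ is within distance $1/2$ of both $p_i$ and $\bar q_i$. Also $V_{m_j}\le2V_{p_j}$, and $K^s$ is doubly stochastic. So (10) and (11) give
$$\sum_i\big(\langle m_i^{(s)},p_i\rangle+\langle m_i^{(s)},\bar q_i\rangle\big)=O(\Gamma(h))\qquad(0\le s\le T).\tag{12}$$

*The factorizations.* Write $[u\to v]=\sum_{a,b}u_av_b(z_b/z_a-1)$, which is bilinear in $u$ and $v$. Set
$$\Lambda_i=\delta[g_i\to\ell_i]+\tfrac1T\big([m_i^{(T)}\to p_i]+[p_i\to m_i^{(T)}]\big),$$
$$\Lambda_i'=\delta[g_i\to\ell_i']+\tfrac1T\big([m_i\to p_i]+[p_i\to m_i^{(T)}]\big).$$
Since $\delta(\ell_i-\ell_i')=p_i-\bar q_i$, the difference of the first terms telescopes:
$$\sum_i[g_i\to p_i-\bar q_i]=\sum_i\Big[g_i-\sum_jK_{ji}g_j\to p_i\Big]=\frac1T\sum_i[m_i-m_i^{(T)}\to p_i].$$
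The remaining terms cancel this exactly. Hence $\sum_i\Lambda_i=\sum_i\Lambda_i'$, which defines $M$.

Because $\sum_ig_i=\sum_im_i$, the mean of $M$ is $\sum_i(m_i+\delta(\ell_i-g_i))=\sum_ip_i$. So $P$, $M$ and $\bar Q$ have the same mean, and the mean of $Q$ is negligibly close to it. This gives Condition 1 for both couplings.

*The couplings.* Sample $m_ie^{\Lambda_i}$ from three ingredients:

- a draw $x\sim m_i$;
- a Poisson($\delta$) number of jumps $u_1\to v_1,\ u_2\to v_2,\dots$, with independent $u_l\sim g_i$ and $v_l\sim\ell_i$;
- a Poisson($2/T$) number of jumps from the last two terms of $\Lambda_i$.

If the jump $u_1\to v_1$ exists, let the sample of $p_i$ be $v_1$. Otherwise let it be $x$, except on an event of probability $\delta-(1-e^{-\delta})\le\delta^2$, where it is a fresh draw from $\ell_i$. This sample has law $p_i$.

Up to orientation, the difference of the two samples consists of these jumps:

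- one between $u_1$ and $x$, with probability at most $\delta$;
- the jumps $u_l\to v_l$ with $l\ge2$, of expected number at most $\delta^2$;
- one between $x$ and the fresh draw, with probability at most $\delta^2$;
- the jumps from the last two terms of $\Lambda_i$.

Conditioned on the presence of any one of these, $\mathbb E\kappa^{-\nu_i}=O(\kappa^{-3})$, because $\delta/\kappa\le1$. Condition 2 follows. The left side of Condition 3 is at most
$$O(\kappa^{-3})\sum_i\Big(\delta\langle g_i,m_i\rangle+\delta^2\langle g_i,\ell_i\rangle+\delta^2\langle m_i,\ell_i\rangle+\delta\langle m_i^{(T)},p_i\rangle\Big).$$
We have $m_i\le2p_i$ and $\delta\ell_i\le p_i$ entrywise. So (12) bounds this by $O(\delta\kappa^{-3})\Gamma(h)\le\kappa\Gamma(h)$.

The same construction couples $m_ie^{\Lambda_i'}$ to $\bar q_i$, using $\delta\ell_i'\le\bar q_i$. To pass from $\bar q_i$ to $q_i$, add one more jump, which occurs with negligible probability. Its presence multiplies $\kappa^{-\nu_i}$ by $1/\kappa$, and the bounds $O(\kappa^{-3})$ above allow for this. Its own contribution to Condition 3 is a negligible multiple of $\sum_a|h_a-h_k|^2\le\Gamma(h)$. ∎

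### 5.2 Proof of Theorem 5.1

(a) Glue the two couplings of Lemma 5.2 along $M$. A sample of $P$ is then a sample of $Q$ plus $y+y'$, where $y$ and $y'$ are sums of small families. By (2), Lemma 4.1(a), the Cauchy–Schwarz inequality and Lemma 4.3,
$$\|PU\|_{4,H}^4\le\mathbb E\,\gamma^{-C_1(2\chi(y)+2\chi(y')+\gamma k)}\le e^{\tilde O(\gamma k)}.$$
Now use $N\le e^{2\gamma k}U$. The same argument bounds $\|MU\|_{4,H}$.

(b) We apply Lemma 4.4 twice. Write $M_S$ and $M_S'$ for the products omitting $S$ in the two factorizations. The first coupling gives
$$NP=\sum_SG_SM_SN+E.$$
By Hölder's inequality,
$$\|E\|_{3/2,H}\le\|E\|_{2,MU}\,\|MU\|_{3,H}^{1/2}.$$
So we can arrange that $\|E\|_{3/2,H}\le e^{-t}/3$, with $|S|\le\tilde O(t)$ and total size $e^{\tilde O(t)}$.

Fix $S$. Apply Lemma 4.4 to the second coupling, with differences $y_i'\sim\mu_i'$, after replacing the pair $(X_i,Y_i)$ by $(y_i',0)$ for each $i\in S$. The family of differences is unchanged. For any $t'\ge\gamma k$, this expands $NM_S'\prod_{i\in S}\mu_i'$ in the measures $Q_{S\cup S'}N$, with error $e^{-t'}$ in the norm $\|\cdot\|_{2,Q_SU}$. By (9), the error in $\|\cdot\|_{2,H}$ is at most $\gamma^{-O(|S|)}e^{-t'}$. Moreover,
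$$M_S=\Big(M_S'\prod_{i\in S}\mu_i'\Big)\cdot\prod_{i\in S}(\mu_i')^{-1}e^{\Lambda_i'-\Lambda_i},$$
and the last product has size $e^{O(|S|)}$. A large enough $t'=\tilde O(t)$ makes the total error of these substitutions at most $e^{-t}/3$.

We now have a combination of measures $Q_{S''}N$ whose coefficient series have total size $e^{\tilde O(t)}$. By (5) and (9), $Q_{S''}N\le e^{\tilde O(t)}H$ pointwise. Truncating the series at a large enough degree $\tilde O(t)$ therefore costs at most $e^{-t}/3$.

(c) Let $\Phi(s)=N^sP$ and $R=1/(40\gamma)$. For real $s\ge0$ we have $\|\Phi(s)\|_1=1$. For $|s|\le R$, inequalities (1) and (11) give, on the torus,
$$|\Phi(s)(z)|\le\exp\big(\Gamma(z)/40-V_P(z)/2\big)\le e^{O(k)}.$$
This bound persists at the points $\zeta z$ of (6), since $|p_i(\zeta z)|^2\le1-V_{p_i}(z)+O(1/W)$. Hence $\|\Phi(s)\|_1\le e^{O(kL)}$.

Fact 2.3 now gives $\|\Phi(s)\|_1\le e^{O(\sqrt\gamma kL)}$ for $|s|\le3$. Expand $P=\Phi(0)$ around $s=1$, and apply Cauchy's estimate on the circle of radius $2$. The polynomial
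$$G=\sum_{j\le D}\frac{(-\log N)^j}{j!}$$
has error at most $2^{-D}e^{O(\sqrt\gamma kL)}$. Take $D=\tilde O(t)$. ∎

## 6 The Learning Algorithm

In this section we prove Theorem 1.1, with $c=1/(50A)$, so that $\sqrt\gamma\,k=k^{1-c}$. Put $t_0=k^{1-c}+\log(4/\epsilon)$. Let $Z=e^{\tilde O(\gamma k)}\ge1$ be the bound in Theorem 5.1(a).

> **Algorithm** `Subexponential-Learn-PMD`
>
> 1. Compute $Q$ by Proposition 3.1. This determines $N$, $U$ and $H=QU$.
> 2. Compute $G$ from Theorem 5.1(c) with $t=t_0$. Set $\eta=\epsilon/(28\,\mathrm{size}(G))$ and $Z_1=Z^7/\eta^6$. Let $\mathrm{clip}$ denote truncation to $[0,Z_1]$, and let $\Psi(u)=\int_0^u\mathrm{clip}(v)\,dv$.
> 3. Let $t=\log(Z_1/\eta^2)$. Let $\mathcal H$ be the set of combinations of the functions $x\mapsto(z^wQ_SN)[x]/H[x]$ allowed by Theorem 5.1(b) for this $t$.
> 4. Draw $e^{\tilde O(t_0)}$ samples from $H$ and from $NP$, simulating the latter by adding noise to samples of $P$. To within $\eta^2$, minimize the empirical version of
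> $$\mathcal R(h)=\mathbb E_H\Psi(h)-\mathbb E_{NP}\,h$$
> over the $h\in\mathcal H$ whose empirical $L^{3/2}(H)$ norm is at most $3Z$. Call the result $\hat h$.
> 5. Let $F=G\cdot(\mathrm{clip}(\hat h)H)$. Output a sampler for the normalized positive part of $F$.

**Overview of Analysis.** The approximation in Theorem 5.1(b) is in $L^{3/2}$, so we use a clipped quadratic loss in place of least squares. The fourth-moment bound in Theorem 5.1(a) controls the points where clipping changes the target.

**Correctness.** Note that $t_0\le t\le\tilde O(t_0)$. The class $\mathcal H$ has $e^{\tilde O(t_0)}$ coefficients, of bounded total absolute value. By (5) and (9), its members are bounded by $e^{\tilde O(t_0)}$. So, with probability at least $39/40$, the empirical loss and the empirical norm are accurate to within $\eta^2$, uniformly over $\mathcal H$. We condition on this event.

Let $\pi=NP/H$ be the density ratio, and let $\pi_0=\min(\pi,Z_1)$. Norms in this paragraph are those of $L^r(H)$. From $\|\pi\|_4\le Z$ we get
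$$\|\pi-\pi_0\|_3\le\eta^2/Z,\qquad\|\pi-\pi_0\|_1\le\eta^2/Z_1.$$
Put $\mathcal R_0(h)=\mathbb E_H[\Psi(h)-\pi_0h]$. By Hölder's inequality, $|\mathcal R(h)-\mathcal R_0(h)|\le4\eta^2$ whenever $\|h\|_{3/2}\le4Z$.

Theorem 5.1(b) supplies $h^*\in\mathcal H$ with $\|h^*-\pi\|_{3/2}\le\eta^2/Z_1$, and this $h^*$ is feasible in Step 4. The integrand of $\mathcal R_0$ is $Z_1$-Lipschitz, so $\mathcal R_0(h^*)\le\mathcal R_0(\pi_0)+2\eta^2$. It follows that $\mathcal R_0(\hat h)\le\mathcal R_0(\pi_0)+13\eta^2$. On the other hand,
$$\mathcal R_0(\hat h)-\mathcal R_0(\pi_0)=\mathbb E_H\int_{\pi_0}^{\hat h}(\mathrm{clip}(v)-\pi_0)\,dv\ge\tfrac12\|\mathrm{clip}(\hat h)-\pi_0\|_2^2.$$

Therefore the measure $\mathrm{clip}(\hat h)H$ is within $7\eta$ of $NP$ in $\ell_1$. By Theorem 5.1(c),
$$\|F-P\|_1\le7\eta\,\mathrm{size}(G)+\epsilon/4\le\epsilon/2.$$
The normalized positive part of $F$ is then within total variation distance $\epsilon/2$ of $P$.

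**Running Time.** Step 4 is a convex program of size $e^{\tilde O(t_0)}$. By (5), $F\le Z_1\,\mathrm{size}(G)\,H$ pointwise. So Step 5 can be implemented by rejection sampling from $H$, with $e^{\tilde O(t_0)}$ trials. It remains to evaluate the ratios in Step 3.

Fix $t'\ge t_0$ with $t'=\tilde O(t_0)$. Replace each Poisson count in $N$ by a binomial with $e^{\tilde O(t')}$ trials. Restrict $\xi^{\otimes(k-1)}$ to vectors with $O(t')$ nonzero entries, each at most $W\cdot\tilde O(t')$ in absolute value. These changes move $H$ and each $Q_SN$ by at most $e^{-t'}$ in $\ell_1$. They turn each of these measures into a nonnegative combination of $e^{\tilde O(t')}$ translated PMDs, with $e^{\tilde O(t')}$ summands each.

The probability that a PMD assigns to a histogram $x$ is $\mathrm{per}(A_x)/\prod_ax_a!$. Here $A_x$ has a row for each summand, and contains $x_a$ copies of the column of probabilities of category $a$. Fact 2.2 approximates this to relative error $e^{-t'}$ in time $e^{\tilde O(t')}$.

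Take $t'=\tilde O(t_0)$ sufficiently large. By Markov's inequality, all the required ratios are then accurate to within $e^{-t'/4}$ outside a set of $H$-mass $e^{-t'/4}$. By Theorem 5.1(a) and (5), this set also has mass at most $e^{-t'/8}$ under $NP$, and under each translate of $H$ used in Step 5.

The algorithm examines only $e^{\tilde O(t_0)}$ points, a bound that does not depend on $t'$. So, for large enough $t'$, these errors add at most $1/40$ to the failure probability and at most $\epsilon/2$ to the error of the sampler. The total time is $e^{\tilde O(t_0)}$, which proves Theorem 1.1. ∎

## 7 A Lower Bound for Moment Matching

We now prove Theorem 1.2. We place narrow CRVs at equally spaced points of a circle. Rotating all of them by half a spacing preserves the low-degree moments, but moves the sum of their positions to the opposite side of the circle.

*Proof of Theorem 1.2.* Write $\mathbf e(x)=e^{2\pi ix}$ and $\alpha_l=\sqrt{2/k}\,\sin(\pi l/k)$. Then $\sum_{l=1}^{k-1}\alpha_l^2=1$ and $\sum_{l=1}^{k-2}\alpha_l\alpha_{l+1}=\cos(\pi/k)$. For $x\in\mathbb R$ and $a\in[k]$, define
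$$p_x(a)=\frac1k\Big|\sum_{l=1}^{k-1}\alpha_l\,\mathbf e\big(l(a/k-x)\big)\Big|^2.$$
Orthogonality of characters shows that $p_x$ is a CRV, and that
$$\sum_ap_x(a)\,\mathbf e(a/k)=\mathbf e(x)\cos(\pi/k).$$

Let $n=\lfloor k^2/10\rfloor$. For $\sigma\in\{0,1/2\}$, let $P^\sigma$ be the PMD with summands $p_{(j+\sigma)/n}$, $j\in[n]$.

For $r\le k/10$, each entry of $p_x^{\otimes r}$ is a trigonometric polynomial in $x$ of degree at most $r(k-2)<n$. Its sum over $n$ equally spaced points does not depend on their offset. By (3), $P^0$ and $P^{1/2}$ have the same moments of degree at most $k/10$.

However,
$$\mathbb E_{X\sim P^\sigma}\,\mathbf e\Big(\sum_aaX_a/k\Big)=\mathbf e\Big(\frac{n+1}2+\sigma\Big)\cos^n(\pi/k).$$
The two values are negatives of each other, and the test function has modulus $1$. Hence
$$d_{TV}(P^0,P^{1/2})\ge\cos^n(\pi/k)\ge1-\pi^2/20>1/2.\qquad∎$$

## 8 Conclusions and Open Problems

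We have shown that arbitrary PMDs can be learned in time subexponential in the dimension, although no algorithm using only moments of degree at most $k/10$ can learn them. Several questions remain.

- Is there an algorithm with running time $\mathrm{poly}(k/\epsilon)$, or even $2^{k^{o(1)}}$? Our expansion has degree at least $\gamma k$, so a different way to learn its coefficients seems necessary.
- Can the factor $\mathrm{polylog}(n)$ be removed from the exponent? For $n\ge2^{k^c}$, Theorem 1.1 does not improve on [DKS16].
- Can subexponential time be achieved together with the polynomial sample size of [DKT15]?
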